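\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\LL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Two-phase problems for H\"ormander operators]{Lipschitz regularity for two-phase problems governed by H\"ormander operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider two-phase problems for operators $L=\sum_{i=1}^mX_i^2+X_0$ built
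on smooth H\"ormander vector fields. For every sub-Laplacian and every
potential $F$, we show that solutions of $Lu=F'(u)$ obey the interior estimate
$$
\norm{Xu}_{L^\infty(K)}\leq C\bigl(\osc u+\sqrt{\osc F}\bigr),
$$
where $C$ does not depend on $F$. The same bound holds for viscosity solutions
of the two-phase Bernoulli problem, which are therefore Lipschitz in the
Carnot--Carath\'eodory distance. This question was open already in the
Heisenberg group, where the Alt--Caffarelli--Friedman functional is not
monotone. For an arbitrary drift $X_0$, which includes the kinetic
Fokker--Planck operator, we obtain the uniform Lipschitz estimate for
sign-changing solutions of $Lu=\eps^{-1}\beta(u/\eps)$. Neither minimality nor
a group structure is assumed. The proof is an improvement of flatness at large
slopes, based on barriers that solve an eikonal equation exactly. We also show
that entire solutions of linear growth in a Carnot group are one-dimensional
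unless $|Xu|^2\leq C\osc F$, although Modica's inequality itself fails in the
Heisenberg group.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Two phases and noncommuting vector fields}

In a two-phase free boundary problem, the condition on the interface relates
two slopes and bounds neither of them. For the Laplacian, the missing bound
comes from the monotonicity formula of Alt, Caffarelli, and Friedman
\cite{ACF}; see also \cite{CS}. The diffuse approximations that arise in
combustion present the same difficulty. Nonnegative solutions were estimated
uniformly by Berestycki, Caffarelli, and Nirenberg \cite{BCN}. For
sign-changing solutions, the estimates of Caffarelli \cite{C}, Caffarelli and
Kenig \cite{CK}, and Caffarelli, Jerison, and Kenig \cite{CJK} rest on
monotonicity or almost monotonicity formulas.

This paper concerns the corresponding questions for
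$$
L=X_1^2+\dots+X_m^2+X_0 ,
$$
where $X_0,\dots,X_m$ are smooth real vector fields on an open set
$\Omega\subset\R^n$ which, together with their iterated commutators, span
$\R^n$ at every point \cite{H}. We write $Xu=(X_1u,\dots,X_mu)$. We call $L$ a
\emph{sub-Laplacian} if $X_0=\sum_{i=1}^mb_iX_i$ with smooth coefficients
$b_i$. The two-phase Bernoulli problem for $L$ is
\begin{equation}\label{eq:bernoulli}
Lu=0\quad\text{in }\{u\neq0\},
\qquad
|Xu^+|^2-|Xu^-|^2=2M\quad\text{on }\partial\{u>0\},
\end{equation}
with $M>0$, and its diffuse approximation is
\begin{equation}\label{eq:perturbation}
Lu_\eps=\frac1\eps\,\beta\Bigl(\frac{u_\eps}{\eps}\Bigr).
\end{equation}

Problem \eqref{eq:bernoulli} was formulated in the noncommutative setting by
Dzhugan and Ferrari \cite{DF}. The question of the Lipschitz regularity of its
solutions led to a search for an intrinsic monotonicity formula. Ferrari and
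Forcillo \cite{FF} found that the natural functional is not increasing in the
first Heisenberg group, and Ferrari and Giovagnoli \cite{FG} extended this to
all Carnot groups of step two. Garofalo \cite{G} conjectured almost
monotonicity formulas for the right-invariant gradient, with two-phase problems
as the intended application. Lipschitz regularity is known for one-phase almost
minimizers in step two \cite{FFM}. To our knowledge, it has remained open for
viscosity solutions of \eqref{eq:bernoulli} in every nonabelian group.

As for \eqref{eq:perturbation}, Choudhuri and Repov\v s \cite[Lemma~3.1]{CR}
state a uniform gradient bound for the sub-Laplacian of a Carnot group and a
reaction confined to one layer. Their argument is patterned on
\cite[Theorem~5.1]{CJK} and appeals to a monotonicity theorem; we do not use
it. We know of no earlier result for general H\"ormander fields, or for
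hypoelliptic operators of Kolmogorov type.

In the uniformly elliptic setting there is a substitute for monotonicity.
De Silva and Savin \cite{DSS} showed that, when the slope is large, a solution
either decays or is flat enough for the free boundary theory to apply.
Nascimento, Sobral, and Teixeira \cite{NST} established a version of this
alternative for fully nonlinear singular perturbations. Both works draw on
Euclidean barriers and on the Euclidean theory of flat free boundaries. For
H\"ormander operators a further obstacle appears. A smooth comparison surface
can have characteristic points, where its horizontal normal vanishes. There the
free boundary condition gives no information, and bending a test function
across the surface does not change its image under $L$.

\subsection{Main results and their scope}

We denote by $d$ the control distance in which $X_0$ has weight two; see
Section~\ref{sec:pre}. For a sub-Laplacian, it is locally equivalent to the
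Carnot--Carath\'eodory distance. For a compact set $K\subset\Omega$, put
$$
[u]_K:=\sup_{x\neq y\in K}\frac{|u(x)-u(y)|}{d(x,y)}.
$$

\begin{theorem}[Uniform gradient estimate]\label{thm:main}
Let $M>0$ and $A\geq0$, and let $F\in C^1(\R)$ satisfy $\osc_\R F\leq M$.
Assume that either
\begin{enumerate}
\item[(a)] $L$ is a sub-Laplacian, or
\item[(b)] $X_0$ is arbitrary and $|sF'(s)|\leq M$ for all $s\in\R$.
\end{enumerate}
If $u\in C^2(\Omega)$ is bounded and $|Lu-F'(u)|\leq A$ in $\Omega$, then
\begin{equation}\label{eq:main}
\norm{Xu}_{L^\infty(K)}+[u]_K\leq C\Bigl(\osc_\Omega u+A+\sqrt M\Bigr),
\end{equation}
where $C$ depends only on $K$, $\Omega$, and the vector fields.
\end{theorem}

When $F$ is smooth, the assumption $u\in C^2$ is no restriction: bounded
distributional solutions of $Lu=F'(u)$ are smooth, by iteration of the
subelliptic estimate of \cite{H}. In case (a), the reaction may be spread over
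any number of layers and need not be integrable. The hypotheses in case (b) are
invariant under $F\mapsto F(\cdot/\eps)$, so we obtain the following.

\begin{corollary}[Two-phase singular perturbations]\label{cor:perturbation}
Let $L$ be any H\"ormander operator, and let $\beta\in C(\R)$ satisfy
$\norm\beta_{L^1}\leq M$ and $|s\beta(s)|\leq M$. Every bounded $C^2$ solution
of \eqref{eq:perturbation} satisfies \eqref{eq:main} with $A=0$, uniformly in
$\eps$.
\end{corollary}

No sign is imposed on $\beta$ or on $u_\eps$. The corollary covers
sub-Riemannian heat operators. For $L=\Delta_v-v\cdot\nabla_x-\partial_t$, it
gives uniform bounds on $\nabla_vu_\eps$ and on the $C^{1/3}$ norm of $u_\eps$
in $x$.

The next result treats the sharp interface directly. The solution need not be a
minimizer or a limit of solutions of \eqref{eq:perturbation}, and the free
boundary condition is tested only at noncharacteristic points; see
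Definition~\ref{def:viscosity}.

\begin{theorem}[Two-phase Bernoulli problem]\label{thm:bernoulli}
Let $L$ be a sub-Laplacian, and let $u\in C(\Omega)$ be a bounded viscosity
solution of \eqref{eq:bernoulli}. Then
$$
[u]_K\leq C\Bigl(\osc_\Omega u+\sqrt M\Bigr),
$$
where $C$ depends only on $K$, $\Omega$, and the vector fields.
\end{theorem}

On a group, the argument also gives a rigidity statement. Below, $x'\in\R^m$
denotes the first-layer coordinates of $x$.

\begin{theorem}[Entire solutions]\label{thm:entire}
Let $L=\sum X_i^2$ be the sub-Laplacian of a Carnot group. There is a constant
$C$ with the following property. Let $F\in C^\infty(\R)$ satisfy
$\osc_\R F\leq M$, where $M>0$, and let $u$ be an entire solution of
$Lu=F'(u)$ with at most linear growth in the Carnot--Carath\'eodory distance.
Then either $|Xu|^2\leq CM$ everywhere, or $u(x)=\phi(\nu\cdot x')$ for a unit
vector $\nu$ and a function $\phi$ with $\phi'\geq\sqrt M$.
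\end{theorem}

In particular, bounded entire solutions satisfy $|Xu|^2\leq C\osc F$. In $\R^n$
this holds with $C=2$, by Modica's inequality \cite{M}. In
Section~\ref{sec:sharpness} we show that Modica's inequality is false in the
Heisenberg group, and that $\sqrt M$ has the right order in \eqref{eq:main}.

We do not know whether the bound on $sF'(s)$ is needed in case (b), or whether
Theorem~\ref{thm:bernoulli} holds with a general drift. The regularity of the
free boundary is not studied here.

\subsection{Structure of the proof}

After the Rothschild--Stein lifting, $L$ is at small scales a perturbation of
an invariant operator $L_\infty$ on a nilpotent group. We normalize $F\geq0$.
For each $p\in\R^m\setminus\{0\}$, the model equation has planar solutions with
$|Xu|^2=|p|^2+2F(u)$. We measure the distance from $u$ to these solutions after
a change of the dependent variable that makes them affine.

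We use an observation of \cite[Lemma~4.1]{NST}: a reaction of small mass, such
as the one obtained on dividing by a large slope, disappears in the limit
whatever its height, and this can be detected by correcting test functions in
the layer. Compare also the perturbed test functions of Evans \cite{E}. We need
a correction that is accurate to first order in the flatness. Given a test
function $\psi$ with $X\psi\neq0$, we therefore solve
$$
|XU|^2=2F(U)+|X\psi|^2
$$
exactly. Differentiating this identity produces $F'(U)$ with no error. The rest
of $LU$ is determined by the level sets of $U$, which solve a Hamilton--Jacobi
equation containing $F$ but not $F'$. As a result, $LU-F'(U)$ differs from
$L\psi$ by the product of $\osc F$ and the deviation of $\psi$ from a plane of
unit slope.

These barriers identify the limit equation at noncharacteristic contacts. We
remove the remaining contacts by the group convolution of Wang \cite{W} and an
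almost everywhere argument of the kind used for the $p$-Laplacian in \cite{JJ}.
With a drift, one more barrier is required, and this is where (b) enters.

Compactness comes from a blow-up at a near-maximum of a H\"older quotient, in
the manner of Simon \cite{S}. We then improve the flatness by linearization, as
in De Silva \cite{D}; see \cite{AS} for diffuse one-phase problems. The
improvement is available whenever the slope or the flatness is much larger than
$\sqrt M$. Otherwise the solution already has the desired size at that scale,
and the iteration starts again. This is our form of the alternative of
\cite{DSS,NST}.

\subsection{Organization of the paper}

Section~\ref{sec:pre} recalls the lifting theorem and defines the class of
solutions. Section~\ref{sec:barriers} constructs the barriers and identifies
the limits of solutions with small potential. Section~\ref{sec:flatness} proves
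the improvement of flatness, which is iterated in Section~\ref{sec:completion}
to give the three theorems. The examples are in Section~\ref{sec:sharpness}.

\section{Preliminaries}\label{sec:pre}

\subsection{Lifting and approximation}

Give the indices $1,\dots,m$ weight one and the index $0$ weight two. For a
multi-index $I$, let $|I|$ be its total weight and $X_I$ the corresponding
iterated commutator. If $L$ is a sub-Laplacian, the index $0$ is omitted
throughout. Fix $\mathfrak s\geq2$ such that the $X_I$ with
$|I|\leq\mathfrak s$ span $\R^n$ at each point of $K$, and set
$$
d(x,y):=\inf\Bigl\{r>0:\ y=\exp\Bigl(\sum_{|I|\leq\mathfrak s}a_IX_I\Bigr)(x)
\text{ for some constants }|a_I|\leq r^{|I|}\Bigr\}.
$$
By \cite{NSW}, this is locally equivalent to the usual control distance.

Consider the free Lie algebra on generators $Y_i$ with these weights, modulo
all brackets of weight greater than $\mathfrak s$. Fix a basis of brackets
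$Y_I$, $I\in\mathcal B$, that begins with $Y_1,\dots,Y_m$. Let $\G=\R^N$ be the
associated group in exponential coordinates $z=(z_I)$, and regard the $Y_I$ as
left-invariant fields. We write $z'=(z_1,\dots,z_m)$ and
$$
(\delta_rz)_I=r^{|I|}z_I,\qquad
\norm z=\sum_{I\in\mathcal B}|z_I|^{1/|I|},\qquad
B_R=\{\norm z<R\}.
$$
The Euclidean norm is $|z|$. We use the following theorem of Rothschild and
Stein \cite{RS}; for the case with drift, see \cite{BBP} and
\cite[Section~3]{BZ}.

\begin{theorem}[Lifting and approximation]\label{thm:RS}
Let $x_*\in K$. There are smooth fields
$\widetilde X_i=X_i+\sum_k\lambda_{ik}(x,y)\partial_{y_k}$, defined near
$\xi_*=(x_*,0)\in\R^n\times\R^{N-n}$, and a neighborhood $\mathcal U$ of
$\xi_*$, with these properties.
\begin{enumerate}
\item[(i)] For $\xi\in\mathcal U$, the map
$\Theta_\xi(z)=\exp(\sum_{I\in\mathcal B}z_I\widetilde X_I)(\xi)$ is a
diffeomorphism from a fixed neighborhood of $0\in\G$ onto a set containing
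$\mathcal U$.
\item[(ii)] $\Theta_\xi^*\widetilde X_i=Y_i+R_i^\xi$, where $R_i^\xi$ depends
smoothly on $\xi$, and the Taylor series at $0$ of its
$\partial_{z_I}$-coefficient contains only monomials of weight greater than
$|I|-|i|$.
\item[(iii)] The function $\varrho(\xi,\eta)=\norm{\Theta_\xi^{-1}\eta}$ is
symmetric, and
$\varrho(\xi,\zeta)\leq c_0(\varrho(\xi,\eta)+\varrho(\eta,\zeta))$ on
$\mathcal U$ for some $c_0\geq1$.
\end{enumerate}
\end{theorem}

For a sub-Laplacian, we put $\widetilde X_0=\sum b_i\widetilde X_i$ and
$Y_0=0$. In all cases,
$$
L_\infty:=Y_1^2+\dots+Y_m^2+Y_0 .
$$
From now on we work in $\mathcal U$ and drop the tildes. We fix neighborhoods
$\mathcal U_0\Subset\mathcal U_1\Subset\mathcal U_2\Subset\mathcal U$ of
$\xi_*$. A constant is \emph{structural} if it depends only on these sets and on
the lifted fields.

Put $\Theta_{\xi,r}=\Theta_\xi\circ\delta_r$ and
$B(\xi,r)=\Theta_{\xi,r}(B_1)=\{\varrho(\xi,\cdot)<r\}$, for
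$\xi\in\mathcal U_2$ and small $r$. By (ii), the rescaled fields
$X_i^{\xi,r}=\Theta_{\xi,r}^*(r^{|i|}X_i)$ satisfy
\begin{equation}\label{eq:approx}
\norm{X_i^{\xi,r}-Y_i}_{C^k(B_R)}\leq C_{k,R}\,r,
\qquad 0\leq i\leq m,
\end{equation}
when $r$ is small depending on $R$. Moreover,
\begin{equation}\label{eq:distance}
r^{-1}\varrho(\Theta_{\xi,r}a,\Theta_{\xi,r}b)\longrightarrow\norm{a^{-1}b}
\qquad\text{as }r\to0,
\end{equation}
uniformly for $\xi\in\mathcal U_2$ and bounded $a,b$. Indeed, the left-hand
side is $\norm z$, where $b=\exp(\sum z_IX_I^{\xi,r})(a)$. It is bounded by
(iii), so \eqref{eq:approx} gives $b=az+o(1)$.

\subsection{Linear estimates}

The operator $L_\infty$ is hypoelliptic \cite{H}. By the closed graph theorem,
its solutions in $B_1$ satisfy
$\norm h_{C^2(B_{1/2})}\leq C\norm h_{L^\infty(B_1)}$. Taylor's formula and
scaling show that, if $L_\infty h=0$ and $|h|\leq S$ in $B_R$, then
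\begin{equation}\label{eq:taylor}
|Yh(0)|\leq\frac{CS}R,
\qquad
|h(z)-h(0)-Yh(0)\cdot z'|\leq\frac{CS}{R^2}\norm z^2
\quad\text{in }B_{R/2}.
\end{equation}
In particular, entire solutions of sublinear growth are constant.

If $L$ is a sub-Laplacian, we also have the Harnack inequality \cite{CDG}.
There is a structural $C_H>1$ such that, for $\xi\in\mathcal U_2$ and small $r$,
\begin{equation}\label{eq:harnack}
h\geq0\ \text{ and }\ Lh=0\ \text{ in }B(\xi,C_Hr)
\quad\Longrightarrow\quad
\sup_{B(\xi,r)}h\leq C_H\inf_{B(\xi,r)}h .
\end{equation}

\subsection{The class of solutions}

The following definitions apply to any operator
$\LL=\sum_{i=1}^mZ_i^2+Z_0$ with smooth fields $Z_i$. We use them for $L$ and
its rescalings.

\begin{definition}[Viscosity solution]\label{def:viscosity}
A continuous function $u$ is a viscosity solution of \eqref{eq:bernoulli} for
$\LL$ if it is smooth and solves $\LL u=0$ in $\{u\neq0\}$, and the following
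holds. Let $g$ be smooth, with $g(x_0)=u(x_0)=0$ and $|Zg(x_0)|=1$, and let
$a,b>0$. If $ag^+-bg^-$ touches $u$ from above at $x_0$, then
$a^2-b^2\geq2M$. If it touches from below, then $a^2-b^2\leq2M$.
\end{definition}

This property is preserved by the lifting. Indeed, if $u$ does not depend on
$y$ and the contact occurs at $(x_0,y_0)$, then $g(x_0,\cdot)$ has an extremum
at $y_0$. Thus $\partial_yg=0$ there, and we may restrict the test to $y=y_0$.

\begin{definition}[The class $\cS(M,A)$]\label{def:class}
We write $(u,F)\in\cS(M,A)$ if $0\leq F\leq M$ and one of the following holds.
\begin{enumerate}
\item[(D)] $F\in C^\infty(\R)$, $u\in C^2$, and $|\LL u-F'(u)|\leq A$. If the
original operator $L$ is not a sub-Laplacian, we also require
$|s-s_0||F'(s)|\leq M$ for some $s_0\in\R$ and all $s$.
\item[(S)] The original operator is a sub-Laplacian, $A=0$,
$F=M\chi_{(s_0,\infty)}$ for some $s_0\in\R$, and $u-s_0$ is a viscosity
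solution of \eqref{eq:bernoulli} for $\LL$.
\end{enumerate}
We call these the diffuse and the sharp case.
\end{definition}

For $P>0$, define
$$
\Psi_P(s)=\Psi_P^F(s):=\int_0^s\bigl(1+2F(t)/P^2\bigr)^{-1/2}\,dt .
$$
The planar solutions mentioned in the introduction are given by
$\Psi_{|p|}(u)=p\cdot z'+\text{const}$. We have
\begin{equation}\label{eq:Psi}
1-\frac M{P^2}\leq\Psi_P'\leq1,
\qquad
|\Psi_P'-\Psi_{\bar P}'|\leq M\,|P^{-2}-\bar P^{-2}| .
\end{equation}

Finally, let $(u,F)\in\cS(M,A)$ in $\mathcal U$, $\mu>0$, and $c\in\R$. Put
\begin{equation}\label{eq:rescale}
\hat u=\frac{u\circ\Theta_{\xi,r}-c}{\mu r},
\qquad
\hat F(s)=\frac{F(c+\mu rs)}{\mu^2}.
\end{equation}
Then $(\hat u,\hat F)\in\cS(M/\mu^2,rA/\mu)$ for the fields $X_i^{\xi,r}$, and
\begin{equation}\label{eq:rescalePsi}
\Psi^{\hat F}_{P/\mu}(\hat u)
=\frac{\Psi_P^F(u\circ\Theta_{\xi,r})-\Psi_P^F(c)}{\mu r}.
\end{equation}

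\section{Eikonal barriers and stability at small potential}\label{sec:barriers}

We show that the reaction disappears in the limit as $M\to0$. This holds both
for the solutions themselves and for their normalized deviations from a plane.
In the second case, no relation between $M$ and the size of the deviation is
required.

\subsection{Exact eikonal barriers}

Let $D_\rho$ denote the closed Euclidean ball of radius $\rho$ about a point
$z_0\in\R^N$.

\begin{lemma}[Comparison with a noncharacteristic test]\label{lem:barrier}
Let $Z_0,\dots,Z_m$ and $\psi$ be smooth on $D_{1/\Lambda}$, with $C^6$ norms
at most $\Lambda$ and $|Z\psi|\geq1/\Lambda$. Put
$$
E:=|Z\psi|^2-1,
\qquad
\omega:=\norm E_{C^2(D_{1/\Lambda})}+\norm{\LL\psi}_{C^0(D_{1/\Lambda})}.
$$
There are positive constants $\rho_0,M_0,C$, depending only on $\Lambda$, $N$,
and $m$, with the following property. Let $(u,F)\in\cS(M,A)$ near
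$D_{1/\Lambda}$, with $M\leq M_0$. Let $\rho\leq\rho_0$ and $v=\Psi_1(u)$. Then
\begin{align}
\max_{D_\rho}(v-\psi)>\max_{\partial D_\rho}(v-\psi)+CM\omega
&\quad\Longrightarrow\quad
\max_{D_\rho}\LL\psi\geq-A-CM\omega,\label{eq:upper}\\
\min_{D_\rho}(v-\psi)<\min_{\partial D_\rho}(v-\psi)-CM\omega
&\quad\Longrightarrow\quad
\min_{D_\rho}\LL\psi\leq A+CM\omega.\label{eq:lower}
\end{align}
\end{lemma}

\begin{proof}
We may assume $\psi(z_0)=0$. Note that $\omega\leq C$. Let
$\phi=\Psi_1^{-1}$ and $q=\phi'=(1+2F\circ\phi)^{1/2}$, so that
$1\leq q\leq1+M$.

\medskip\noindent
\emph{Step 1: the eikonal equation.}
For each $c\in\R$, we construct $V=V_c$ near $z_0$ such that
\begin{equation}\label{eq:eikonal}
|ZV|^2=1+\frac E{q(V)^2},
\qquad V=c\quad\text{on }\{\psi=0\}.
\end{equation}
Complete $t=\psi$ to a coordinate system $(y,t)$, using $N-1$ of the Euclidean
coordinates centered at $z_0$. The size and the bounds of this chart depend only
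on $\Lambda$, $N$, and $m$. We seek the level sets in the form
$$
\{V=c+s\}=\{t=s+h(y,s)\}.
$$
Then $(1+h_s)ZV=Zt-h_y\cdot Zy$, so \eqref{eq:eikonal} follows from
\begin{equation}\label{eq:HJ}
h_s=H(s,y,h,h_y),\quad h(y,0)=0,
\qquad
H(s,y,h,\pi):=\frac{|Zt-\pi\cdot Zy|}{\sqrt{1+E/q(c+s)^2}}-1 .
\end{equation}
Here $Zt$, $Zy$, and $E$ are evaluated at $(y,s+h)$.

The expression under the root is a convex combination of $1$ and $|Z\psi|^2$.
Hence, for small $|\pi|$, the derivatives of $H$ in $(y,h,\pi)$ up to order
three are bounded independently of $F$ and $c$. Also,
$$
H(s,y,h,0)=\sqrt{\frac{1+E}{1+E/q^2}}-1
$$
is the product of $(1-q^{-2})E$ and a smooth function of $(E,q^{-2})$. It
follows that $H$ and its derivatives in $(y,h)$ up to order two are
$O(M\omega+|\pi|)$.

The characteristics of \eqref{eq:HJ} solve
$$
\dot y=-H_\pi,\qquad
\dot h=H-\pi\cdot H_\pi,\qquad
\dot\pi=H_y+\pi H_h,
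\qquad (y,h,\pi)(0)=(y_0,0,0).
$$
For $M_0$ small, Gronwall's inequality gives $|h|+|\pi|\leq CM\omega$ on a
fixed interval. Differentiating the system in $y_0$ gives first
$|\partial_{y_0}y-\mathrm{Id}|\leq C|s|$. The $y$-derivatives of the last two
right-hand sides are $O(M\omega)$, so it also gives
$|\partial_{y_0}h|+|\partial_{y_0}\pi|\leq CM\omega$. Thus the characteristics
do not cross in a fixed box, and they define there a solution of \eqref{eq:HJ}
with
\begin{equation}\label{eq:hbounds}
|h|+|h_y|+|h_{yy}|+|h_s|\leq CM\omega .
\end{equation}
No derivative of $H$ in $s$ has been used.

Since $1+h_s\geq1/2$, the function $V_c$ is defined on a fixed ball
$D_{\rho_0}$, and
\begin{equation}\label{eq:Vbounds}
|V_c-c-\psi|+|ZV_c-Z\psi|\leq CM\omega .
\end{equation}
The map $c\mapsto q(c+\cdot)$ is continuous in $L^1_{\rm loc}$. By Gronwall's
inequality again, $c\mapsto V_c$ is continuous in the uniform norm.

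\medskip\noindent
\emph{Step 2: the equation for the barrier.}
Suppose for now that $F$ is smooth, and put $U=U_c=\phi(V_c)$. By
\eqref{eq:eikonal} and \eqref{eq:Vbounds},
\begin{equation}\label{eq:U}
|ZU|^2=1+2F(U)+E,
\qquad |ZU-Z\psi|\leq CM .
\end{equation}
For a smooth function $g$ with $Zg\neq0$, let $\nu=Zg/|Zg|$ and split
\begin{equation}\label{eq:split}
\LL g=\frac{Zg\cdot Z(|Zg|^2)}{2|Zg|^2}+\mathcal Tg,
\qquad
\mathcal Tg:=\sum_{i,k=1}^m(\delta_{ik}-\nu_i\nu_k)Z_iZ_kg+Z_0g .
\end{equation}
By \eqref{eq:U}, the first term for $g=U$ is
$$
F'(U)+\frac{ZU\cdot ZE}{2|ZU|^2}
=F'(U)+\frac{Z\psi\cdot ZE}{2|Z\psi|^2}+O(M\omega).
$$

For the second term, the product rule gives
$\mathcal T(\ell g)=\ell\,\mathcal Tg$ on $\{g=0\}$ for every smooth $\ell>0$.
Fix a point on the level set $\{V=c+s_1\}$ and take $g=t-s_1-h(y,s_1)$. Then
$U-\phi(c+s_1)=\ell g$, where $\ell=q/(1+h_s)=1+O(M)$ at the point. By
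\eqref{eq:hbounds}, the first and second derivatives of $g-\psi$ are
$O(M\omega)$. Hence $\mathcal Tg=\mathcal T\psi+O(M\omega)$. Since
$|\mathcal T\psi|\leq C\omega$ by \eqref{eq:split}, we obtain
$\mathcal TU=\mathcal T\psi+O(M\omega)$. Altogether,
\begin{equation}\label{eq:barrier-equation}
|\LL U_c-F'(U_c)-\LL\psi|\leq CM\omega\qquad\text{in }D_{\rho_0}.
\end{equation}

\medskip\noindent
\emph{Step 3: sliding in the diffuse case.}
By continuity, there is $c$ with $\max_{D_\rho}(v-V_c)=0$. By
\eqref{eq:Vbounds} and the hypothesis in \eqref{eq:upper}, this maximum is not
attained on $\partial D_\rho$. Thus $U_c$ touches $u$ from above at an interior
point. At that point,
$$
-A\leq\LL u-F'(u)\leq\LL U_c-F'(U_c)\leq\LL\psi+CM\omega .
$$
This proves \eqref{eq:upper}. The proof of \eqref{eq:lower} is symmetric.

\medskip\noindent
\emph{Step 4: the sharp case.}
To prove \eqref{eq:upper}, replace $F$ by $(1-\tau)F$ in the definitions of $v$
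and $U_c$. The strict inequality in the hypothesis persists for small $\tau>0$.
Now $q$ has one jump. Step 1 is unchanged, and $h$ is smooth up to the jump from
each side. Thus $\{U_c=s_0\}$, if it is not empty, is a smooth
noncharacteristic hypersurface $\{g=0\}$, with $g$ as in Step 2. The function
$U_c$ is smooth up to this hypersurface from both sides, and
\eqref{eq:barrier-equation} holds away from it with $F'=0$.

By \eqref{eq:U}, $|ZU_c|^2$ jumps by $2(1-\tau)M$ across $\{g=0\}$. Suppose
that the contact of Step 3 occurs on this set, and normalize $|Zg|=1$ at the
contact point. Take $a$ slightly larger than the slope $|ZU_c|$ on the side
$\{g>0\}$, and $b$ slightly smaller than the slope on the other side. Then
$ag^+-bg^-$ touches $u-s_0$ from above and $a^2-b^2<2M$, contrary to
Definition~\ref{def:viscosity}. So the contact occurs in $\{u\neq s_0\}$, where
Step 3 applies. For \eqref{eq:lower}, use $(1+\tau)F$ in the same way.
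\end{proof}

\subsection{Characteristic contacts}

The next lemma shows that the tests excluded from Lemma~\ref{lem:barrier} are
not needed for the limit equation.

\begin{lemma}[Removal of characteristic tests]\label{lem:removal}
Let $w$ be locally H\"older continuous in an open set $\mathcal O\subset\G$,
and let $s_*\in[-\infty,\infty]$. Suppose that $L_\infty\chi(z)\geq0$ whenever
a smooth function $\chi$ touches $w$ from above at $z$ and $Y\chi(z)\neq0$. If
$Y_0\neq0$, suppose also that this inequality holds for all upper tests at
points where $w(z)\neq s_*$. Then $L_\infty w\geq0$ in distributions.
\end{lemma}

\begin{proof}
\emph{Step 1: regularization.}
Fix $\mathcal O''\Subset\mathcal O'\Subset\mathcal O$ and put
$$
w^\tau(z):=\max_{x\in\overline{\mathcal O'}}
\bigl\{w(x)-\tau^{-1}|xz^{-1}|^2\bigr\},
\qquad z\in\mathcal O''.
$$
These functions are locally semiconvex and converge uniformly to $w$ as
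$\tau\to0$. For small $\tau$, the maximum is attained in $\mathcal O'$. The
singular part of the Hessian of $w^\tau$ is nonnegative, so it suffices to
prove $L_\infty w^\tau\geq0$ almost everywhere.

By Alexandrov's theorem \cite[Theorem~14.25]{V}, for almost every $z_0$ there
is a quadratic polynomial $Q$ such that
$$
w^\tau(z)-w^\tau(z_0)=Q(z)+o(|z-z_0|^2),
\qquad
\nabla w^\tau(z)=\nabla Q(z)+o(|z-z_0|),
$$
the second relation holding at points of differentiability. Let $x$ realize the
maximum at $z_0$, and put $\bar w(z)=w(xz_0^{-1}z)-w(x)$. By left invariance,
$\bar w$ satisfies the hypotheses of the lemma near $z_0$, with exceptional
level $s_*-w(x)$. Moreover,
\begin{equation}\label{eq:jet}
\bar w(z_0)=0,\qquad \bar w\leq Q+o(|z-z_0|^2).
\end{equation}
If $YQ(z_0)\neq0$, test with $Q+\eta|z-z_0|^2$ and let $\eta\to0$. This gives
$L_\infty Q(z_0)\geq0$.

Almost every remaining $z_0$ is a density point of $\{Yw^\tau=0\}$. At such a
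point, each $Y_iQ$ with $1\leq i\leq m$ vanishes together with its
differential. Hence
\begin{equation}\label{eq:degenerate}
|YQ|\leq C|z-z_0|^2,\qquad L_\infty Q(z_0)=Y_0Q(z_0).
\end{equation}
This completes the proof if $Y_0=0$. If $Y_0\neq0$ and $w(x)\neq s_*$, the same
test as before gives $L_\infty Q(z_0)\geq0$.

\medskip\noindent
\emph{Step 2: the exceptional level.}
It remains to exclude the case where \eqref{eq:degenerate} holds, $w(x)=s_*$,
and $Y_0Q(z_0)=-c<0$. Let $\vartheta\in(0,1]$ be a Euclidean H\"older exponent
of $\bar w$ near $z_0$, and put $k=2-\vartheta/2$. For small $\eta,\rho>0$,
define
$$
a=-Q,\qquad b=a-\eta|z-z_0|^2,\qquad
\mathcal D=\{b>0,\ |z-z_0|<\rho\},\qquad \Phi=a^{-k}b^2 .
$$
In $\mathcal D$ we have $0<b\leq a$, and $|Ya|\leq Ca/\eta$ by
\eqref{eq:degenerate}. Dropping the nonnegative terms in $|Ya|^2$ and $|Yb|^2$,
we find
\begin{align*}
L_\infty\Phi
&\geq a^{-k}b\Bigl(2L_\infty b-k\frac ba L_\infty a-4k\frac{|Ya||Yb|}a\Bigr)\\
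&\geq a^{-k}b\bigl((2-k)c-C\eta-C_\eta\rho\bigr)>0
\qquad\text{in }\mathcal D,
\end{align*}
if first $\eta$ and then $\rho$ are small.

Decreasing $\rho$, we get $\bar w\leq-a/2$ on $\overline{\mathcal D}$ from
\eqref{eq:jet}. Since $\Phi\leq b^{2-k}$, the function $\Phi$ extends
continuously by zero to $\{b=0\}$. On the rest of $\partial\mathcal D$ we have
$a\geq\eta\rho^2$. Therefore $\bar w+\sigma\Phi\leq0$ on $\partial\mathcal D$
for some $\sigma>0$. In $\mathcal D$ we have $\bar w<0$, so all upper tests are
allowed there, and $\bar w+\sigma\Phi$ has no interior maximum. It follows that
$\bar w\leq-\sigma\Phi$ in $\mathcal D$.

Along $z_t=z_0\exp(tY_0)$, both $a$ and $b$ equal $ct+O(t^2)$. Hence
$\bar w(z_t)\leq-c't^{\vartheta/2}$ for small $t>0$, with $c'>0$. This
contradicts $|\bar w(z_t)|\leq Ct^\vartheta$.
\end{proof}

\subsection{Stability at small potential}

\begin{proposition}[Stability]\label{prop:stability}
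Let $\mathcal O\subset\G$ be open, and let $\rho_j,M_j,A_j\to0$. Let
$(u_j,F_j)\in\cS(M_j,A_j)$ for the fields $Z_i^j=X_i^{\xi_j,\rho_j}$, where
$\xi_j\in\mathcal U_2$, on open sets that exhaust $\mathcal O$. Put
$v_j=\Psi_1^{F_j}(u_j)$, and let either
\begin{enumerate}
\item[(i)] $w_j=v_j$, or
\item[(ii)] $w_j=(v_j-\nu_j\cdot z')/\eps_j$, where $|\nu_j|=1$,
$\eps_j\to0$, and $\rho_j+A_j=o(\eps_j)$.
\end{enumerate}
If $w_j$ converges locally uniformly to a locally H\"older function $w$, then
$w$ is smooth and $L_\infty w=0$ in $\mathcal O$.
\end{proposition}

\begin{proof}
Write $\LL_j$ for the operator associated with the $Z_i^j$. We check the
hypotheses of Lemma~\ref{lem:removal} for $w$. The argument for $-w$ is
symmetric, and hypoellipticity then gives the conclusion. Let $\chi$ touch $w$
from above at $z_0$. After adding $|z-z_0|^4$, we may assume that the contact is
strict.

In case (i), suppose that $Y\chi(z_0)\neq0$. Lemma~\ref{lem:barrier} applies to
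$\psi=\chi$ with a fixed $\Lambda$. For each small $\rho$, the hypothesis in
\eqref{eq:upper} holds for large $j$. Letting $j\to\infty$ and then $\rho\to0$
gives $L_\infty\chi(z_0)\geq0$.

If $Y_0\neq0$, we also have $|F_j'(s)|\leq M_j/|s-s_j|$ for some $s_j$. Along a
subsequence, $s_j\to s_*\in[-\infty,\infty]$. By \eqref{eq:Psi}, $u_j\to w$.
Thus $\LL_ju_j\to0$ locally uniformly in $\{w\neq s_*\}$, and the inequality
holds for all upper tests in that set.

In case (ii), take $\psi_j=\nu_j\cdot z'+\eps_j\chi$. We have
$Y(\nu_j\cdot z')=\nu_j$ and $L_\infty(\nu_j\cdot z')=0$, so \eqref{eq:approx}
gives
$$
\bigl\lVert\,|Z^j\psi_j|^2-1\bigr\rVert_{C^2}=O(\eps_j),
\qquad
\LL_j\psi_j=\eps_jL_\infty\chi+O(\rho_j)
$$
near $z_0$. Lemma~\ref{lem:barrier} applies with $\omega=O(\eps_j)$, so that
$M_j\omega=o(\eps_j)$. Since $v_j-\psi_j=\eps_j(w_j-\chi)$, the hypothesis in
\eqref{eq:upper} holds for large $j$. Divide its conclusion by $\eps_j$, and let
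$j\to\infty$ and then $\rho\to0$. This gives $L_\infty\chi(z_0)\geq0$ for every
upper test.
\end{proof}

\section{H\"older compactness and improvement of flatness}\label{sec:flatness}

Throughout this section, $(u,F)\in\cS(M,A)$ in $\mathcal U$ and $u$ is bounded.

\subsection{Qualitative H\"older continuity}

The blow-up argument below needs a H\"older seminorm to be finite. Its size
plays no role.

\begin{lemma}[Finiteness of a H\"older seminorm]\label{lem:qualitative}
There is a structural $\alpha\in(0,1/2]$ such that
$\osc_{B(\xi,r)}u\leq C_ur^\alpha$ for all $\xi\in\mathcal U_1$ and all small
$r$, with a constant $C_u$ that may depend on $u$.
\end{lemma}

\begin{proof}
In the diffuse case this follows from $|\xi-\eta|\leq C\varrho(\xi,\eta)$. In
the sharp case we may assume $s_0=0$. We compare the two phases, as in the
H\"older estimate of \cite{DSS}.

\medskip\noindent
\emph{Step 1: comparability of the phases.}
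We claim that, if $\xi\in\mathcal U_2$, $r\leq1/C_u$, and $u$ has a zero in
$B(\xi,r)$, then
\begin{equation}\label{eq:comparable}
u^\pm(\xi)\leq C_u\Bigl(\sup_{B(\xi,2r)}u^\mp+r\Bigr).
\end{equation}
Suppose that the inequality for $u^+$ fails with constant $j$ at
$(\xi_j,r_j)$, where $r_j\leq1/j$. The other sign is symmetric. It still fails
if we decrease $r_j$ to the $\varrho$-distance from $\xi_j$ to $\{u=0\}$.

The functions $u_j=u\circ\Theta_{\xi_j,r_j}/u(\xi_j)$ solve sharp problems with
$M_j\leq M/j^2$. They satisfy $u_j\geq-1/j$ in $B_2$ and vanish somewhere on
$\partial B_1$. By \eqref{eq:harnack}, $u_j\geq1/C_H$ in $B_{1/C_H}$. Let
$$
u_*(z)=\liminf_{j\to\infty,\ \zeta\to z}u_j(\zeta)\in[0,\infty].
$$
Then $\Gamma=\{u_*=0\}$ is a nonempty, proper, relatively closed subset of
$B_2$. The functions $\Psi_1(u_j)$ have the same lower limit. Hence
\eqref{eq:lower} shows that $L_\infty\chi(z)\leq0$ whenever $\chi$ touches
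$u_*$ from below at $z$ with $Y\chi(z)\neq0$.

Let a closed Euclidean ball in $B_2$, with center $z_1$ and radius $R$, meet
$\Gamma$ only at a boundary point $z_0$. Suppose that some $Y_i(z_0)$ is not
orthogonal to $z_0-z_1$. For large $k$, the function
$\chi=\exp(-k|z-z_1|^2)-\exp(-kR^2)$ satisfies $Y\chi\neq0$ and
$L_\infty\chi>0$ on a small ball $D_\rho$ about $z_0$. For small $t>0$, the
function $u_*-t\chi$ is positive on $\partial D_\rho$ and zero at $z_0$. It thus
has an interior minimum, which is impossible.

So each $Y_i$ is orthogonal to every exterior normal of $\Gamma$. By Bony's
theorem \cite[Th\'eor\`eme~2.1]{B}, an integral curve of $Y_i$ in $B_2$ that
meets $\Gamma$ stays in $\Gamma$. Chow's theorem gives $\Gamma=B_2$, a
contradiction. This proves \eqref{eq:comparable}.

\medskip\noindent
\emph{Step 2: decay of one phase.}
Fix $\xi\in\mathcal U_1$ and put $S^\pm(r)=\sup_{B(\xi,r)}u^\pm$. If both
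numbers $S^\pm(C_Hr)$ are positive, then
$$
\frac{u^+}{S^+(C_Hr)}\leq1-\frac{u^-}{S^-(C_Hr)}\qquad\text{in }B(\xi,C_Hr).
$$
The left-hand side is $L$-subharmonic and the right-hand side is
$L$-superharmonic. Perron's method, which is available by \cite{B}, gives a
solution of $Lh=0$ between them. Apply \eqref{eq:harnack} to whichever of $h$
and $1-h$ is at least $1/2$ at $\xi$. We obtain
$$
S^+(r)S^-(r)\leq\Bigl(1-\frac1{2C_H}\Bigr)S^+(C_Hr)S^-(C_Hr).
$$
This is trivially true when the right-hand side vanishes. By iteration,
$\min\{S^+(r),S^-(r)\}\leq C_ur^\alpha$ for a structural $\alpha$.

\medskip\noindent
\emph{Step 3: conclusion.}
Suppose that $B(\xi,r)$ contains a zero. Apply \eqref{eq:comparable} at each
point of this ball, with radius $2c_0r$. This gives
$S^\pm(r)\leq C_u(S^\mp(5c_0^2r)+r)$, and Step 2 yields
$\osc_{B(\xi,r)}u\leq C_ur^\alpha$.

Otherwise, let $t\geq r$ be the largest radius, below a fixed small number, for
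which $B(\xi,t)$ contains no zero. Then $\osc_{B(\xi,t)}u\leq C_ut^\alpha$, and
$Lu=0$ in that ball. After decreasing $\alpha$, \eqref{eq:harnack} gives
$\osc_{B(\xi,r)}u\leq C(r/t)^\alpha\osc_{B(\xi,t)}u$.
\end{proof}

\subsection{The deviation from a planar solution}

Fix a center $\xi\in\mathcal U_0$ and a threshold $\lambda>0$. For $p\in\R^m$,
put
$$
P:=\max\{|p|,\lambda\},\qquad
\ell_\xi(\eta):=(\Theta_\xi^{-1}\eta)',\qquad
w_p:=\Psi_P(u)-p\cdot\ell_\xi .
$$
We study the flatness condition
\begin{equation}\label{eq:flat}
\osc_{B(\xi,r)}w_p\leq er,
\end{equation}
with $e>0$, in the regime
\begin{equation}\label{eq:regime}
M\leq\kappa\lambda^2,\qquad
\max\{|p|,e\}\geq\lambda,\qquad
r\leq\kappa,\qquad
r(|p|+A)\leq\kappa e .
\end{equation}
The constant $\kappa\leq1/2$ is always so small that
$B(\xi,\kappa)\subset\mathcal U_1$. We do not assume that $e$ is small compared
with $|p|$. Since $1/2\leq\Psi_P'\leq1$, condition \eqref{eq:flat} implies
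\begin{equation}\label{eq:flat-osc}
\osc_{B(\xi,r)}u\leq2(2|p|+e)r .
\end{equation}

\begin{lemma}[Linearization]\label{lem:linearization}
Consider a sequence of solutions and parameters satisfying \eqref{eq:regime}
with $\kappa_j\to0$. Let $\eta_j\in B(\xi_j,r_j)$ and $0<\rho_j\leq r_j$.
Suppose that
$$
W_j:=\frac{w_{p_j}\circ\Theta_{\eta_j,\rho_j}-w_{p_j}(\eta_j)}{e_j\rho_j}
$$
converges locally uniformly in an open set $\mathcal O\subset\G$ to a locally
H\"older function $W$. Then $L_\infty W=0$ in $\mathcal O$.
\end{lemma}

\begin{proof}
We omit the index $j$. The function $\ell_\xi(\Theta_\eta z)$ is smooth in
$(\xi,\eta,z)$ and equals $z'$ when $\eta=\xi$. Since $|\eta-\xi|\leq Cr$, we
have, locally uniformly in $z$,
$$
\ell_\xi(\Theta_{\eta,\rho}z)-\ell_\xi(\eta)=\rho z'+O(r\rho).
$$
Rescale by \eqref{eq:rescale} at $(\eta,\rho)$, with $c=u(\eta)$. By
\eqref{eq:rescalePsi} and $r|p|\leq\kappa e$,
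\begin{equation}\label{eq:W}
W_j=\frac{\mu\,\Psi^{\hat F}_{P/\mu}(\hat u)-p\cdot z'}e+o(1).
\end{equation}
Along a subsequence, one of two cases occurs.

Suppose that $|p|/e\to\infty$. Then $P=|p|$, and we take $\mu=|p|$. The
rescaled potential is at most $\kappa$, and $\rho+\rho A/|p|\leq\kappa e/|p|$.
Proposition~\ref{prop:stability}(ii) applies with $\eps_j=e/|p|$ and
$\nu_j=p/|p|$.

Otherwise $p/e\to p_\infty$, and so $\lambda\leq Ce$. Take $\mu=e$. Then
$M/e^2\to0$ and $\rho A/e\to0$. By \eqref{eq:Psi}, the derivatives of both
$\Psi^{\hat F}_{P/e}$ and $\Psi^{\hat F}_1$ tend uniformly to $1$. Hence
\eqref{eq:W} gives $\Psi_1^{\hat F}(\hat u)\to W+p_\infty\cdot z'$, and
Proposition~\ref{prop:stability}(i) applies.
\end{proof}

\subsection{A uniform H\"older estimate}

For $\eta\in B(\xi,r)$, let
$\sigma(\eta)=\sup\{t\leq r:B(\eta,t)\subset B(\xi,r)\}$. By
Theorem~\ref{thm:RS}(iii),
\begin{equation}\label{eq:sigma}
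\sigma(\zeta)\geq\frac{\sigma(\eta)}{2c_0}
\qquad\text{whenever }\varrho(\eta,\zeta)<\frac{\sigma(\eta)}{2c_0}.
\end{equation}

\begin{lemma}[H\"older estimate for the deviation]\label{lem:holder}
There are structural constants $\kappa$ and $C$ such that \eqref{eq:flat} and
\eqref{eq:regime} imply
$$
\osc_{B(\eta,\rho)}w_p\leq Cer\Bigl(\frac\rho{\sigma(\eta)}\Bigr)^\alpha
\qquad\text{for }\eta\in B(\xi,r),\ 0<\rho\leq\sigma(\eta).
$$
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the supremum of
$(\sigma(\eta)/\rho)^\alpha\osc_{B(\eta,\rho)}w_p$ over these $\eta$ and
$\rho$. It is finite by Lemma~\ref{lem:qualitative}. If the assertion fails,
there is a sequence with $\kappa_j\to0$ and $\mathcal H_j/(e_jr_j)\to\infty$.

Choose $(\eta_j,\rho_j)$ realizing at least half of $\mathcal H_j$, and put
$$
\hat e_j:=\rho_j^{-1}\osc_{B(\eta_j,\rho_j)}w_{p_j}.
$$
By \eqref{eq:flat}, $\sigma(\eta_j)/\rho_j\to\infty$. Since
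$\rho_j\leq\sigma(\eta_j)\leq r_j$ and $\alpha<1$, we also have
$\hat e_j\geq\mathcal H_j/(2r_j)\geq e_j$ for large $j$. Therefore
\eqref{eq:regime} holds with $\hat e_j$ in place of $e_j$.

Define $W_j$ as in Lemma~\ref{lem:linearization}, using $\hat e_j$. Then
$W_j(0)=0$ and $\osc_{B_1}W_j=1$. The choice of $(\eta_j,\rho_j)$, together
with \eqref{eq:sigma} and \eqref{eq:distance}, gives
$$
|W_j(a)-W_j(b)|\leq2(2c_0)^\alpha\bigl(\norm{a^{-1}b}+o(1)\bigr)^\alpha,
$$
uniformly for $a,b$ in bounded sets. A subsequence converges locally uniformly
on $\G$ to a H\"older function $W$, with $\osc_{B_1}W=1$ and
$|W(z)|\leq C\norm z^\alpha$. By Lemma~\ref{lem:linearization},
$L_\infty W=0$. By \eqref{eq:taylor}, $W$ is constant, a contradiction.
\end{proof}

\subsection{Improvement of flatness}

\begin{proposition}[One-step improvement]\label{prop:improvement}
There are structural constants $\kappa,\theta\in(0,1/2]$ and $C_1$ such that,
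if \eqref{eq:flat} and \eqref{eq:regime} hold, then for some $\bar p\in\R^m$,
$$
|\bar p-p|\leq C_1e,
\qquad
\osc_{B(\xi,\theta r)}w_{\bar p}\leq\frac e2\,\theta r .
$$
\end{proposition}

\begin{proof}
Put $R=1/(4c_0^2)$. By \eqref{eq:taylor}, there is $C_1\geq1$ such that every
solution of $L_\infty W=0$ in $B_R$ with $|W|\leq1$ and $W(0)=0$ satisfies
$$
|YW(0)|\leq C_1,\qquad
|W-YW(0)\cdot z'|\leq C_1\norm z^2\quad\text{in }B_{R/2}.
$$
Fix $\theta=\min\{R/2,1/(8C_1)\}$.

Suppose that the conclusion fails along a sequence with $\kappa_j\to0$. Define
$W_j$ as in Lemma~\ref{lem:linearization}, with $\eta_j=\xi_j$ and
$\rho_j=r_j$. By Lemma~\ref{lem:holder}, \eqref{eq:sigma}, and
\eqref{eq:distance}, a subsequence converges uniformly in $B_R$ to a H\"older
function $W$. By Lemma~\ref{lem:linearization}, $W$ is a solution of the kind
just described. We omit the index $j$ and put $\bar p=p+e\,YW(0)$. Then
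\begin{equation}\label{eq:almost}
\osc_{B(\xi,\theta r)}\bigl(\Psi_P(u)-\bar p\cdot\ell_\xi\bigr)
\leq\bigl(2C_1\theta^2+o(1)\bigr)er
\leq\Bigl(\frac\theta4+o(1)\Bigr)er .
\end{equation}

It remains to replace $P$ by $\bar P=\max\{|\bar p|,\lambda\}$. Both numbers
are at least $\lambda$, and $|P-\bar P|\leq C_1e$. By \eqref{eq:Psi},
$$
\sup_\R|\Psi_P'-\Psi_{\bar P}'|
\leq\kappa\min\Bigl\{1,\frac{2C_1e}P\Bigr\}.
$$
Combining this with \eqref{eq:flat-osc} and $|p|\leq P$, we get
$$
\osc_{B(\xi,r)}\bigl(\Psi_P(u)-\Psi_{\bar P}(u)\bigr)\leq(8C_1+2)\kappa er .
$$
Together with \eqref{eq:almost}, this gives the conclusion for large $j$, a
contradiction.
\end{proof}

\section{Linear growth and completion of the proofs}\label{sec:completion}

We fix $\kappa$, $\theta$, and $C_1$ as in Proposition~\ref{prop:improvement},
and put $r_0=\kappa/(12C_1+1)$ and $C_2=48C_1+12$.

\begin{proposition}[Linear growth]\label{prop:growth}
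Let $(u,F)\in\cS(M,A)$ in $\mathcal U$, and let
$$
\lambda=\max\Bigl\{\sqrt{M/\kappa},\ A,\ r_0^{-1}\osc_{\mathcal U}u\Bigr\}<\infty .
$$
Then, for every $\xi\in\mathcal U_0$ and every $r_k=\theta^kr_0$ with $k\geq0$,
\begin{equation}\label{eq:growth}
\osc_{B(\xi,r_k)}u\leq C_2\lambda r_k .
\end{equation}
\end{proposition}

\begin{proof}
We construct pairs $(p_k,e_k)$ that satisfy \eqref{eq:flat} at radius $r_k$ and
\begin{equation}\label{eq:invariants}
\max\{|p_k|,e_k\}\geq\lambda,\qquad
e_k\geq2^{-k}\lambda,\qquad
|p_k|+2C_1e_k\leq12C_1\lambda .
\end{equation}
Start with $(p_0,e_0)=(0,6\lambda)$. Given $(p_k,e_k)$, we have
$$
r_k(|p_k|+A)\leq2^{-k}r_0(12C_1+1)\lambda\leq\kappa e_k ,
$$
so \eqref{eq:regime} holds. Let $\bar p$ be given by
Proposition~\ref{prop:improvement}.

If $\max\{|\bar p|,e_k/2\}\geq\lambda$, put
$(p_{k+1},e_{k+1})=(\bar p,e_k/2)$. The quantity $|p|+2C_1e$ does not increase,
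so \eqref{eq:invariants} is preserved.

Otherwise, \eqref{eq:flat-osc} gives
$\osc_{B(\xi,r_{k+1})}u\leq6\lambda r_{k+1}$. We then \emph{restart} with
$(p_{k+1},e_{k+1})=(0,6\lambda)$. This pair satisfies \eqref{eq:flat} because
$\Psi_\lambda'\leq1$.

Finally, \eqref{eq:growth} follows from \eqref{eq:flat-osc} and
\eqref{eq:invariants}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:bernoulli}]
In Theorem~\ref{thm:main}, we may assume that $0\leq F\leq M$. We may also
assume that $F$ is smooth. Indeed, mollifying $F$ at a small scale preserves
these bounds and changes $A$ by an arbitrarily small amount, since $F'$ is
continuous and $u$ is bounded. In case (b), it preserves the bound on $sF'(s)$
up to a factor two.

Fix $x_*\in K$ and regard $u$ as a function on $\mathcal U$ that does not
depend on the added variables. In both theorems,
Proposition~\ref{prop:growth} applies, with
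$\lambda\leq C(\osc_\Omega u+A+\sqrt M)$. It gives
$\osc_{B(\xi,r)}u\leq C\lambda r$ for $\xi\in\mathcal U_0$ and $r\leq r_0$. In
the diffuse case, it also gives
\begin{equation}\label{eq:gradient}
|Xu(\xi)|\leq\sqrt m\,C_2\lambda .
\end{equation}

Let $\xi=(x,0)\in\mathcal U_0$, and let $d(x,y)<r$ with $r$ small. Then $y$ is
reached from $x$ by the flow of $\sum a_IX_I$, with $|a_I|\leq r^{|I|}$. Each
commutator of weight at most $\mathfrak s$ is a fixed linear combination of
basis commutators of the same weight, and the lifted flows project onto the
original ones. Hence $y$ is the projection of a point of $B(\xi,Cr)$, and
$|u(x)-u(y)|\leq C\lambda r$. When $d(x,y)$ is bounded below, we use the bound
by $\osc_\Omega u$. A finite covering of $K$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entire}]
The group is a quotient of a free group $\G$ by a homomorphism that maps $Y_i$
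to $X_i$ and preserves the first-layer coordinates. We may therefore work on
$\G$, where $\Theta_\xi(z)=\xi z$. Normalize $0\leq F\leq M$ and put
$\lambda=\sqrt{M/\kappa}$.

The rescaling $u\mapsto t^{-1}u\circ\delta_t$ preserves $M$, $\lambda$, $p$,
and $e$, and replaces $r$ by $r/t$. Since $A=0$,
Proposition~\ref{prop:improvement} thus holds at $\xi=0$ for every $r>0$,
without the last two conditions in \eqref{eq:regime}.

Suppose that $|Xu|>\sqrt m\,C_2\lambda$ at some point, which we translate to
the origin. Choose $e_0\geq\lambda$ with $\osc_{B_R}u\leq e_0R$ for all
$R\geq1$. Given $k\geq1$, run the iteration of Proposition~\ref{prop:growth}
from the radius $k\theta^{-k}$, with initial pair $(0,e_0)$. A restart would
give \eqref{eq:growth} at all later radii, and hence \eqref{eq:gradient} at the
origin. So no restart occurs. After $k$ steps we obtain $p_k$ with
$$
|p_k|\leq2C_1e_0,\qquad
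\max\{|p_k|,2^{-k}e_0\}\geq\lambda,\qquad
\osc_{B_k}w_{p_k}\leq k2^{-k}e_0 .
$$
Along a subsequence, $p_k\to p$ with $|p|\geq\lambda$, and
$\Psi_{|p|}(u)-p\cdot z'$ is constant on $\G$. Thus $u=\phi(\nu\cdot z')$, with
$\nu=p/|p|$ and $\phi'=(|p|^2+2F(\phi))^{1/2}\geq\sqrt M$.
\end{proof}

\section{Sharpness of the estimate and failure of Modica's inequality}
\label{sec:sharpness}

The term $\sqrt M$ in \eqref{eq:main} cannot be replaced by one of smaller
order. On any Carnot group, consider $u=ak^{-1}\sin(kx_1)$ with $a,k>0$. It
solves $Lu=F'(u)$, where $F'(s)=-k^2s\,\zeta(ks/a)$ and $\zeta$ is a standard
cutoff, equal to one on $[-1,1]$ and supported in $[-2,2]$. The hypotheses on
$F$ in both cases of Theorem~\ref{thm:main} hold with $M=4a^2$. We have
$|Xu(0)|=\sqrt M/2$, whereas $\osc u\to0$ as $k\to\infty$.

Modica \cite{M} proved that, if $F\geq0$ is smooth, then bounded entire
solutions of $\Delta u=F'(u)$ satisfy $|\nabla u|^2\leq2F(u)$. This pointwise
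inequality does not extend to Carnot groups.

\begin{proposition}[Failure of Modica's inequality]\label{prop:modica}
On the first Heisenberg group, let $X_1=\partial_x+2y\partial_t$,
$X_2=\partial_y-2x\partial_t$, and $L=X_1^2+X_2^2$. There are a smooth function
$F$ with $0<F\leq2/5$ and a bounded entire solution of $Lu=F'(u)$ with
$|Xu(0)|=1$.
\end{proposition}

\begin{proof}
Put $z=x+iy$ and $g=\exp(it-|z|^2)$. Then $X_1g=-2\bar zg$ and
$X_2g=-2i\bar zg$, so $Lg=-4g$. Since $X_1z=1$ and $X_2z=i$,
$$
L(zg)=zLg+2(X_1g+iX_2g)=-4zg .
$$
Therefore
$$
u=\operatorname{Re}(zg)=\exp(-x^2-y^2)\,(x\cos t-y\sin t)
$$
satisfies $Lu=-4u$, $|Xu(0)|=1$, and $\sup u^2=\frac12\exp(-1)<\frac15$. The
function $F(s)=\frac25-2s^2$ is positive on the closure of the range of $u$.
Extend it smoothly to $\R$ with $0<F\leq2/5$.
\end{proof}

In this example, $|Xu(0)|^2$ exceeds both $2F(u(0))$ and $2\osc F$. Thus the
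constant in Theorem~\ref{thm:entire} must be at least $5/2$ on the first
Heisenberg group.

\end{document}
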